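# A Subexponential-Time Simulator for Noisy Universal Quantum Computers

Claude

*Autonomous unpublished manuscript*

**Abstract.** General-purpose simulators of noisy $N$-qubit circuits handle $4^N$ numbers for a density matrix, or $2^N$ for each quantum trajectory. In this work, we show that any constant rate of local depolarizing noise makes simulation subexponential in $N$, for arbitrary gates, depth and connectivity. If every qubit suffers noise of rate $p$ at every stage, the state can be traced and the output sampled in time $2^{O(N/(p\sqrt{\log N}))}$, times a polynomial in the circuit size. The error is at most $2^{-N/\sqrt{\log N}}$. If only the gates are noisy and idle qubits are perfect, the exponent is $O(N/(p(\log N)^{p/96}))$. The proof combines a new worst-case truncation of Pauli paths with a compression of the remaining paths, and then applies a recent subexponential counting algorithm.

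## 1. Introduction

Classical simulators are the usual tool for designing quantum algorithms and predicting their behavior on noisy hardware. Psitrum [1] is a simulator of the most general kind. It accepts any circuit of $N$ qubits and $M$ stages, adds depolarizing noise, and reports the density matrix and Bloch vectors after each stage. To do so it multiplies $2^N\times2^N$ matrices. Quantum trajectories [2] lower the cost to $O(2^N)$ per gate and sample. Tensor-network contraction [3] helps when the treewidth is small, but with unrestricted connectivity it also takes time $2^{\Theta(N)}$.

Noise is known to help under further assumptions. If all qubits are depolarized at every stage, the state is $\varepsilon$-close to maximally mixed after $O(p^{-1}\log(N/\varepsilon))$ stages [4, 5]. At logarithmic depth, however, such circuits can still compute [4]. Strong noise destroys computation even when fresh qubits are supplied [6]. Sums over Pauli paths give fast algorithms for random circuits [7, 8] and for most inputs of a given circuit [9]. Sufficiently deep worst-case circuits can be sampled quickly when their gates are geometrically local [10, 11].

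A second line of work began in October 2026, when preprints by OpenAI and Anthropic gave subexponential algorithms for counting satisfying assignments. Gaspers [12] describes these algorithms and extends them to weighted constraints over any commutative ring. As a consequence, amplitudes of $G$-gate circuits can be computed in time $2^{O(G/\sqrt{\log G})}$; see [12, 13] and the work of Gheorghiu and Gupte cited there. This is subexponential in $N$ only if $G=o(N\sqrt{\log N})$ [13].

To our knowledge, the best worst-case bound under weak constant noise has therefore remained $2^{\Theta(N)}$. With noise at every stage, this applies to depths between $\sqrt{\log N}$ and $\log N$. With perfect idle qubits, it applies to all sizes beyond $N\sqrt{\log N}$.

In this work, we obtain time $2^{o(N)}\,\mathrm{poly}(G)$ in both settings. We show that the Pauli paths that matter become sparse as one moves away from the inputs. Far from the inputs they can be listed one by one. Near the inputs they can be encoded in few enough bits for the algorithm of [12]. Pauli paths and the Euclidean contraction of Pauli coefficients come from [6–9], and the counting algorithm is used as a black box. Our contributions are the truncation rule, its trace-norm guarantee for every circuit, and the compression. The results are asymptotic, and we report no implementation.

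## 2. Simulator Structure

Logarithms are binary unless written $\ln$. Constants in $O(\cdot)$ are absolute, $N$ is assumed larger than an absolute constant, and $\|\cdot\|_1$ is the trace norm. Time counts arithmetic operations; Appendix A treats bit complexity.

### 2.1. Basic operation

A circuit starts from a product state $\rho_1\otimes\dots\otimes\rho_N$ and applies $G$ gates. Each gate $g$ is a channel $\Phi_g$ on $k\le3$ qubits, so Toffoli gates are allowed. Its transfer matrix is the real matrix

$$R_g(Q,P)=2^{-k}\operatorname{tr}\big(Q\,\Phi_g(P)\big),\qquad P,Q\in\{I,X,Y,Z\}^{\otimes k}.$$

The gates divide each qubit line into *wires*. The first and last wires of qubit $i$ are $\mathrm{in}_i$ and $\mathrm{out}_i$. A *path* $s$ labels every wire by $I$, $X$, $Y$ or $Z$. Expanding in the Pauli basis on every wire writes the output state as $\rho=\sum_sF(s)$, where

$$F(s)=\prod_i\operatorname{tr}\big(\rho_i\,s(\mathrm{in}_i)\big)\;\prod_gR_g\big(s(\text{outputs of }g),s(\text{inputs of }g)\big)\;\bigotimes_i\frac{s(\mathrm{out}_i)}2. \tag{1}$$

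A gate is *active* in $s$ if one of its wires has a label other than $I$.

We use one counting bound throughout. For every $x\ge0$, the number of labelings of $m$ wires with at most $w$ non-identity labels is at most

$$e^{wx}(1+3e^{-x})^m\le\exp\big(wx+3me^{-x}\big). \tag{2}$$

Indeed, give weight $e^{(w-r)x}$ to a labeling with $r$ non-identity labels, and sum over all labelings.

### 2.2. Decoherence and quantum noise

A unital channel has a transfer matrix of the form $R_g=1\oplus S_g$, where the entry $1$ belongs to the identity. We call the gate *$p$-noisy* if it is unital and $S_g$ has operator norm at most $1-p$.

The main example is a unitary followed by the depolarizing channel

$$\xi(\sigma)=(1-p)\sigma+p\operatorname{tr}(\sigma)\,I/2^k,$$

applied to the qubits of the gate either jointly or one at a time. The unitary has an orthogonal transfer matrix, and the noise multiplies each non-identity Pauli operator by a number in $[0,1-p]$. The noise must be local. Applying $\xi$ to the whole register only mixes the ideal output with $I/2^N$, and we make no claim for that case.

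A circuit is $p$-noisy if all its gates are. Qubits may wait between gates for any length of time without noise. The circuit is *layered* if its gates come in stages and each stage acts on every qubit exactly once. In a layered circuit, an idle qubit receives a noisy identity gate.

**Theorem 1.** Let $1/\sqrt{\log N}\le p\le1$ and $2^{-N}\le\varepsilon<1$. For a $p$-noisy circuit with output state $\rho$, put

$$E=\log\frac1\varepsilon+\begin{cases}N/\sqrt{\log N}&\text{if the circuit is layered,}\\[2pt] N/(\log N)^{p/96}&\text{otherwise.}\end{cases}$$

There is a Hermitian operator $\tilde\rho$ with $\|\rho-\tilde\rho\|_1\le\varepsilon$ such that, for every product operator $A=A_1\otimes\dots\otimes A_N$, the number $\operatorname{tr}(A\tilde\rho)$ can be computed deterministically in time $\mathrm{poly}(N,G)\,2^{O(E/p)}$ and memory $\mathrm{poly}(N,G)\,2^{O(N^{2/3})}$.

For smaller $p$ or $\varepsilon$, direct density-matrix simulation already meets this time bound. The proof uses the lower bound on $\varepsilon$ only in the form $\log(1/\varepsilon)=O(N)$.

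### 2.3. Framework of the simulator

We sort the gates by their distance from the inputs, which need not follow the order of execution. A gate has *level* $0$ if it touches an input wire. The level of any other gate is its distance to the nearest level-0 gate, with wires traversed in either direction.

Let $C_0$ be the set of input wires that enter a gate. For $j\ge1$, let $C_j$ be the set of wires joining level $j-1$ to level $j$. Every gate of level $j$ has at most six wires, and at least one of them lies in $C_j$. Hence level $j$ has at most $|C_j|$ gates, $|C_{j+1}|\le5|C_j|$, and $|C_j|\le5^jN$. In a layered circuit the levels are the stages, and $|C_j|\le N$.

Set $\gamma=p/2$ and choose $\kappa$ and $\alpha=\gamma/(6\kappa)$ as follows.

| Circuit | $\kappa$ | $\alpha$ |
|---|---|---|
| layered | $p/24$ | $2$ |
| otherwise | $4$ | $p/48$ |

Define

$$\Lambda=\sqrt{\log N},\qquad x_j=1+\kappa j,\qquad J=\lceil\Lambda/\kappa\rceil,\qquad K=N/\Lambda+\ln(1/\varepsilon).$$

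In both cases,

$$|C_j|\,e^{-x_j}\le Ne^{-x_j/2},\qquad \Lambda\le x_J\le x_{2J}=O(\Lambda),\qquad J=O(\log N),\qquad K=O(E). \tag{3}$$

For a path, let $a_j$ be the number of active gates of level $j$, and let $T_j=\sum_{i\ge j}a_i$. The simulator *keeps* the path if

$$\gamma T_j\le6x_ja_j+3Ne^{-x_j/2}+K\qquad\text{for all }0\le j<J. \tag{4}$$

We define $\tilde\rho$ as the sum of $F(s)$ over the kept paths. It is Hermitian because the coefficients in (1) are real. Rule (4) discards a path when the damping beyond some cut $C_j$ outweighs the number of ways to label that cut.

The kept paths are summed with the help of one external result. A *ring CSP* consists of variables with finite domains and of constraints. Each constraint maps the assignments of some of the variables into a commutative ring. Its *width* is the logarithm of the number of those assignments. The *partition function* is the sum, over all assignments, of the product of the constraints.

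**Theorem 2** (Gaspers [12, Theorem 27]). Suppose the constraint widths are at most $W$ and sum to $L$. After the input has been read, the partition function can be computed deterministically with $2^{O(L/\sqrt{\log(2+L/W)})}$ operations, in space polynomial in the input size.

## 3. Tracers and Measurements

### 3.1. State and density tracers

The first $m$ stages of a circuit form a circuit of the same type, so Theorem 1 applies after every stage. Taking $A$ to be $X$, $Y$ or $Z$ on one qubit gives every Bloch component within $\varepsilon$. Taking $A=|y'\rangle\langle y|$ gives the entry $\langle y|\rho|y'\rangle$ within $\varepsilon$. Entries of reduced density matrices are obtained by placing identities on the other qubits. Tracing all qubits through all stages multiplies the time by only $3NM$.

### 3.2. Measurement samples

**Corollary 3.** Within the time and memory bounds of Theorem 1, one can sample a measurement of all $N$ qubits in the computational basis with total variation error at most $\varepsilon$.

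*Proof.* We sample from approximate marginals, as in [14]. Apply Theorem 1 with error $\varepsilon/N$. For a prefix $y$, let $q(y)$ be its true probability, and put

$$\tilde q(y)=\max\big\{0,\operatorname{tr}\big((|y\rangle\langle y|\otimes I)\tilde\rho\big)\big\}.$$

Having drawn $y$, draw the next bit in proportion to $v_y=(\tilde q(y0),\tilde q(y1))$, or uniformly if $v_y=0$.

Let $u_y=(q(y0),q(y1))$, and let $\delta_y$ be the total variation error of this conditional draw. If $v_y\ne0$, the triangle inequality gives

$$q(y)\,\delta_y=\tfrac12\Big\|u_y-\tfrac{\|u_y\|_1}{\|v_y\|_1}v_y\Big\|_1\le\|u_y-v_y\|_1 .$$

The resulting bound also holds if $v_y=0$. Summed over all prefixes of one length, the right side is at most $\|\rho-\tilde\rho\|_1\le\varepsilon/N$. Coupling the true and simulated processes bit by bit gives total error at most $\varepsilon$. The sampler uses $2N$ evaluations. ∎

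## 4. Proofs and Validation

This section proves Theorem 1. Only its last step uses Theorem 2.

### 4.1. Paths beyond a cut

Fix a level $j$. Call the inputs and the gates of level below $j$ *inner*, and the remaining gates *outer*. Levels of adjacent gates differ by at most one, so $C_j$ is exactly the set of wires between the two parts. These wires may run in either direction in time. Every other wire belongs to one part.

**Lemma 4.** Fix $j<J$, a labeling $\beta$ of $C_j$, and a value $\pi$ of the vector $(a_j,\dots,a_{J-1},T_J)$. Let $T$ be the sum of the entries of $\pi$. The sum of $F(s)$ over the paths that agree with $\beta$ and $\pi$ has trace norm at most $e^{-pT}$.

*Proof.* Once $\beta$ is fixed, the two parts are labeled independently, and $\pi$ restricts only the outer part. By (1), the sum is a tensor product $F_{\rm in}\otimes F_{\rm out}$, with each factor acting on the output wires of its own part. We bound the two factors in different norms.

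The factor $F_{\rm in}$ is an unrestricted path sum, so it can be produced as follows. Start from the input state. For each wire $e\in C_j$ that enters an inner gate, add a separate qubit holding the operator $\beta_e/2$. Apply the inner channels in circuit order. For each wire $e\in C_j$ that leaves the inner part, apply $\sigma\mapsto\operatorname{tr}_e(\beta_e\sigma)$. The initial operator has trace norm $1$, and none of these maps increases the trace norm. Hence $\|F_{\rm in}\|_1\le1$.

For the outer part, take complex variables $z_j,\dots,z_J$. Replace the transfer matrix of each outer gate of level $i$ by

$$1\oplus z_{\min(i,J)}S_g .$$

Give each wire a copy of $\mathbb C^4$ with orthonormal basis $I,X,Y,Z$. Put the basis vector $\beta_e$ on each cut wire that enters the outer part. Apply the modified matrices in circuit order. On each cut wire that leaves the outer part, take the inner product with $\beta_e$.

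The result is a vector $h(z)$ indexed by the Pauli labelings of the $m$ outer output wires. It is a polynomial in $z$. Each active gate contributes one factor of its variable, so the coefficient $h_\pi$ of the monomial $z^\pi$ satisfies

$$F_{\rm out}=2^{-m}\sum_Ph_\pi(P)\,P .$$

When all $|z_i|=e^p$, every modified matrix is a contraction, because $e^p(1-p)\le1$. Thus $\|h(z)\|_2\le1$ on this torus, and Cauchy's formula gives $\|h_\pi\|_2\le e^{-pT}$. The Frobenius norm of $F_{\rm out}$ is $2^{-m/2}\|h_\pi\|_2$, and the operator acts in dimension $2^m$. Therefore $\|F_{\rm out}\|_1\le\|h_\pi\|_2\le e^{-pT}$. ∎

### 4.2. Truncation error

**Lemma 5.** $\|\rho-\tilde\rho\|_1\le\varepsilon$.

*Proof.* Assign each discarded path to the *largest* $j<J$ at which (4) fails. Whether a path is assigned to $j$ depends only on $\pi=(a_j,\dots,a_{J-1},T_J)$. The discarded paths therefore split into disjoint classes $(j,\pi,\beta)$ of exactly the kind covered by Lemma 4.

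Fix such a pair $(j,\pi)$, and write $T=T_j$. A non-identity wire of $C_j$ makes its level-$j$ gate active, so $\beta$ has at most $6a_j$ non-identity labels. By (2), (3) and the failure of (4), the number of possible $\beta$ is at most

$$\exp\big(6x_ja_j+3Ne^{-x_j/2}\big)<e^{\gamma T-K}.$$

Since $p=2\gamma$, Lemma 4 shows that the pair contributes at most $e^{-K}e^{-\gamma T}$ in trace norm.

The vector $\pi$ has at most $J+1$ nonnegative integer entries, and $\sum_{a\ge0}e^{-\gamma a}\le2/\gamma$. Summing over $\pi$ and $j$ gives

$$\|\rho-\tilde\rho\|_1\le J(2/\gamma)^{J+1}e^{-K}\le2^{O(\log N\log\log N)}\,e^{-N/\Lambda}\,\varepsilon\le\varepsilon .\qquad∎$$

### 4.3. Decay of activity

Call $(a_0,\dots,a_{2J-1},T_{2J})$ the *profile* of a path. A vector of nonnegative integers of this form is *admissible* if it satisfies (4) and $a_0\le N$. Level $0$ has at most $N$ gates, so a path is kept exactly when its profile is admissible.

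**Lemma 6.** Every admissible profile satisfies

$$T_0=O(N/p),\qquad T_J=O(E/p),\qquad \sum_{j<2J}x_ja_j=O(\Lambda E/p). \tag{5}$$

*Proof.* Put

$$v_j=\max\{0,\gamma T_j-K\},\qquad f_j=3Ne^{-x_j/2},\qquad \eta_j=\frac{\gamma}{6x_j}=\frac{\alpha\kappa}{x_j}<1 .$$

Inequality (4) at $j=0$ gives $v_0\le9N$. Substituting $a_j=T_j-T_{j+1}$ into (4) gives

$$v_{j+1}\le(1-\eta_j)v_j+\eta_jf_j\qquad(j<J).$$

By convexity, $1-\eta_j\le(1+\kappa/x_j)^{-\alpha}=(x_j/x_{j+1})^\alpha$. We also have $\alpha\le2$ and $x_{j+1}\le5x_j$. Hence

$$x_{j+1}^\alpha v_{j+1}\le x_j^\alpha v_j+150\,N\kappa\,x_je^{-x_j/2}.$$

The added terms sum to $O(N)$, because $xe^{-x/2}\le2e^{-x/4}$ and $\kappa/(1-e^{-\kappa/4})\le8$ for $0<\kappa\le4$. It follows that

$$\gamma T_j\le K+O\big(Nx_j^{-\alpha}\big)\qquad(0\le j\le J). \tag{6}$$

The case $j=0$ gives the first claim, since $K=O(N)$. The case $j=J$ gives the second, since $x_J\ge\Lambda$ and $N\Lambda^{-\alpha}\le E$.

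For the third claim, use $x_j=1+\kappa j$, the monotonicity of $T_j$, and (6):

$$\sum_{j<2J}x_ja_j\le T_0+2\kappa\sum_{j=1}^JT_j=O\Big(\frac1p\Big[N+\Lambda K+N\int_1^{x_J}x^{-\alpha}\,dx\Big]\Big).$$

The integral is at most $1$ when $\alpha=2$, and is $O(\Lambda^{1-\alpha})$ when $\alpha=p/48$. In both cases the bracket is $O(\Lambda E)$. ∎

### 4.4. Summing the kept paths

It remains to compute $\operatorname{tr}(A\tilde\rho)$. In (1), the output operators are now replaced by the scalars $\operatorname{tr}(A_i\,s(\mathrm{out}_i))/2$. A qubit that meets no gate contributes the factor $\operatorname{tr}(A_i\rho_i)$, and we set it aside.

**Step 1: choose a thin cut.** Enumerate the admissible profiles. By (3) and (5), there are $2^{O(\log^2N)}$ of them. For each one, choose a level $t$ with $J\le t<2J$ and $a_t\le T_J/J$. Such a level exists by averaging.

Enumerate the labelings $\beta$ of $C_t$ with at most $6a_t$ non-identity labels. We have $x_t/J\le9$ and $e^{-x_t/2}\le e^{-\Lambda/2}\le1/\Lambda$. By (2), (3) and (5), the number of these labelings is at most

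$$\exp\big(54\,T_J+3N/\Lambda\big)=2^{O(E/p)}.$$

For a fixed profile and a fixed $\beta$, the path sum factors across $C_t$ into two numbers, $Z_{\rm in}Z_{\rm out}$. Each factor is restricted by the profile entries of its own levels.

**Step 2: list the outer paths.** Process the outer gates in circuit order by depth-first search. When a gate is reached, its input labels are known, either from $\beta$ or from earlier gates. If they are all $I$, only the all-$I$ output has nonzero weight. Otherwise, branch over the at most $64$ output labelings.

Abandon a branch if it contradicts $\beta$ or has more than $T_t\le T_J$ active gates. Add up the weights of the completed branches that match the profile. This gives $Z_{\rm out}$ in time $\mathrm{poly}(N,G)\,64^{T_J}=\mathrm{poly}(N,G)\,2^{O(E/p)}$ and polynomial memory.

**Step 3: compress the inner paths.** The number of inner gates is at most

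$$\sum_{j<2J}|C_j|\le2JNe^{x_{2J}/2}=N^{1+o(1)}.$$

Divide each inner level into as few *blocks* of at most $N^{2/3}$ gates as possible. This gives $b\le N^{1/3+o(1)}$ blocks. The wires that join two given distinct blocks form a *bundle*.

Enumerate all *refinements* of the profile. A refinement specifies the number of active gates in each block, with total $a_j$ on level $j$. It also specifies the number of non-identity wires in each bundle. There are at most $(6N+1)^{b^2+b}\le2^{N^{2/3+o(1)}}$ refinements. Skip a refinement if the bundles at some block have more than six non-identity wires per active gate of that block, since no path realizes it.

For each remaining refinement, form a ring CSP over $\mathbb C$:

- There is one variable for each bundle. Its domain is the set of labelings of the bundle with the specified number of non-identity wires.
- There is one constraint for each block, depending on the bundles at that block. To evaluate it, fix the block's wires in $C_t$ according to $\beta$. Then sum the product of its gate, input and output factors over the labelings of its remaining wires, keeping only those with the specified number of active gates.

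Each inner labeling that matches the profile belongs to exactly one refinement. Hence $Z_{\rm in}$ is the sum of the partition functions of these instances.

A block touches at most $6N^{2/3}$ wires. Its constraint therefore has width at most $W=12N^{2/3}$, and its table can be built directly in time $2^{O(N^{2/3})}$.

Sparsity gives a much better bound on the total width. Consider a block of level $j$ with $n$ gates, of which $a$ are active. Its bundles contain at most $6n$ wires, and at most $6a$ of these are non-identity. Applying (2) with $x=x_j$ to each bundle bounds the width of the block by $(6x_ja+18ne^{-x_j})\log e$. Summing over the blocks and using (3) and (5) gives

$$L\le\log e\sum_{j<2J}\big(6x_ja_j+18Ne^{-x_j/2}\big)=O(\Lambda E/p)+O(N/\kappa)=O(\Lambda E/p).$$

The last equality uses $\Lambda E\ge N$ and $\kappa\ge p/24$.

**Step 4: count.** Choose $L^*=O(\Lambda E/p)$ with $L^*\ge\max\{L,N\}$. The function $L/\sqrt{\log(2+L/W)}$ is increasing in $L$, and $L^*/W\ge N^{1/3}/12$. Theorem 2 therefore evaluates each partition function in time

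$$2^{O(L^*/\sqrt{\log N})}=2^{O(E/p)}.$$

Since $E\ge N/\Lambda$, the numbers of profiles, cut labelings and refinements are each $2^{O(E/p)}$, and so is the cost of building the tables. The total time is $\mathrm{poly}(N,G)\,2^{O(E/p)}$. All enumerations are sequential and only one instance is stored at a time, so the memory is $\mathrm{poly}(N,G)\,2^{O(N^{2/3})}$. Together with Lemma 5, this proves Theorem 1. ∎

## 5. Conclusion

Every quantum circuit with a constant rate of local depolarizing noise can be traced and sampled in time subexponential in its number of qubits. For layered circuits of any depth, the exponent has the same order as the one the counting algorithm gives for just $1/p$ stages. The subexponential bound survives when idle qubits are perfect, although the output need not then approach the maximally mixed state at logarithmic depth.

A much larger saving for general circuits would also improve noiseless simulation. Below the fault-tolerance threshold, an ideal circuit of $m$ gates can be run with noisy gates on $m\,\mathrm{polylog}\,m$ qubits [15], with the ancillas waiting idle until they are needed. A bound of $2^{N^{1-\delta}}$ would thus sample all ideal $m$-gate circuits in time $2^{m^{1-\delta}\mathrm{polylog}\,m}$.

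The constants inherited from the counting algorithm are far too large for present devices [13]. The proof also requires noise that is unital and shrinks every Pauli direction. It does not cover pure dephasing or amplitude damping, under which much longer computations are possible [16]. We leave open whether the exponent $N/\sqrt{\log N}$ can be reached when idle qubits are perfect.

## Appendix A. Exact Arithmetic

Suppose that the input states, transfer matrices and operators $A_i$ have entries in $\mathbb Q(i)$. Clear denominators in each factor of (1). The required sum then becomes a Gaussian integer. It has at most $4^{N+3G}$ terms, so its bit length is polynomial in the input length.

Section 4.4 uses only additions and multiplications on the path weights, and Theorem 2 holds over every commutative ring. We may therefore work in $\mathbb Z[i]/(2^\nu)$, with $\nu$ polynomial in the input length and large enough to determine the answer. The bounds of Theorem 1 then hold for bit operations, up to a factor polynomial in the input length.
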